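\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{cite}
\usepackage{hyperref}

\algrenewcommand\algorithmicrequire{\textbf{Input:}}
\algrenewcommand\algorithmicensure{\textbf{Output:}}
\newcommand{\runin}[1]{\par\smallskip\noindent\textbf{#1}\hspace{0.8em}}

\newtheorem{openproblem}{Open Problem}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\textnormal{\textsc{Opt}}}
\newcommand{\hull}{\operatorname{hull}}
\newcommand{\dep}{\operatorname{depth}}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\ga}{\mathsf{a}}
\newcommand{\gb}{\mathsf{b}}
\newcommand{\gL}{\mathsf{L}}
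\newcommand{\gR}{\mathsf{R}}

\title{Nearly Tight Approximation Bounds for Minimum Dilation Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The \emph{dilation} of a spanning tree on $n$ points is the largest factor by which it stretches a distance. De Berg, Conradi, Kramer, Nusser and Wong recently showed that the minimum dilation $\opt$ in the Euclidean plane can be approximated within a factor $\tilde O(n^{14/15})$. No hardness of approximation was known in the plane.

We show that the correct exponent is $1/2$. In any metric space, we compute a spanning tree of dilation $O(\opt^2\log n)$ in polynomial time, which yields an $O(\sqrt{n\log n})$-approximation. Conversely, an $n^{1/2-\eps}$-approximation is NP-hard already in the plane. Under the Exponential Time Hypothesis, our ratio is optimal up to a polylogarithmic factor.
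\end{abstract}

\section{Introduction}

A spanning tree connects a set of points with as few edges as possible, and pays for this with detours. Its dilation measures the worst of them. For a set $S$ of $n$ points with distance function $d$, the dilation of a spanning tree $T$ is the maximum of $d_T(p,q)/d(p,q)$ over all pairs of distinct points, where $d_T$ is the distance along $T$. We write $\opt$ for the smallest dilation of any spanning tree on $S$. Up to a constant factor, $\opt$ is also the least distortion with which $S$ embeds into a tree metric~\cite{Gupta}.

In 1996, Eppstein~\cite{Eppstein} asked whether a minimum dilation tree in the Euclidean plane can be computed or approximated in polynomial time. The minimum spanning tree (MST) is an $(n-1)$-approximation. Cheong, Haverkort and Lee~\cite{CHL} proved that the MST can be off by a linear factor and that the exact problem is NP-hard. The first sublinear ratio, $O(n^{14/15}\log^3 n)$, was obtained this year by de Berg, Conradi, Kramer, Nusser and Wong~\cite{BCKNW}. They identify $\sqrt n$ as a barrier for their approach, and they ask about higher dimensions and doubling spaces. On the other side, even a PTAS for the plane had not been excluded. This leaves the following question.

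\begin{openproblem}\label{op}
What is the best polynomial-time approximation ratio for the minimum dilation tree in the plane? Is a sublinear ratio possible in other metric spaces?
\end{openproblem}

\subsection{Our contribution}

We answer Open Problem~\ref{op} up to lower-order factors. The algorithm uses no geometry.

\begin{theorem}[Main theorem]\label{thm:main}
Given any metric space on $n$ points, a spanning tree of dilation $O(\min\{\opt^2\log n,\ n\})$ can be computed in $O(n^5\log n)$ time. This is an $O(\sqrt{n\log n})$-approximation.
\end{theorem}

Neither the exponent of $n$ in the ratio nor the exponent of $\opt$ in the dilation can be lowered. The barrier noted in~\cite{BCKNW} thus belongs to the problem itself.

\begin{theorem}[Hardness]\label{thm:hard}
Fix $\eps\in(0,1/2)$, and consider polynomial-time algorithms for point sets in the Euclidean plane.
\begin{enumerate}[label=(\alph*),nosep]
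\item Unless $\mathrm{P}=\mathrm{NP}$, none has approximation ratio $n^{1/2-\eps}$, and none always returns a tree of dilation $O(\opt^{2-\eps}\log^{O(1)}n)$.
\item Under the Exponential Time Hypothesis (ETH), none has approximation ratio $\sqrt n/\log^4 n$.
\end{enumerate}
\end{theorem}

\subsection{Other related work}

\runin{Bounded spread.} For a general metric with spread $\Delta$, B\u{a}doiu, Indyk and Sidiropoulos~\cite{BIS} compute a tree embedding of distortion $(\opt\cdot\log n)^{O(\sqrt{\log\Delta})}$. Theorem~\ref{thm:main} replaces this by a polynomial in $\opt$ and $\log n$, independent of $\Delta$. Nayyeri and Raichel~\cite{NR} give a $(1+\eps)$-approximation for doubling metrics whose running time depends exponentially on $\opt$ and also depends on $\Delta$.

\runin{Unweighted graphs.} The metric of an unweighted graph admits a constant-factor approximation~\cite{BIS}, with factor $6$ due to Chepoi, Dragan, Newman, Rabinovich and Vax\`es~\cite{CDNRV}. If the tree must be a subgraph, Emek and Peleg~\cite{EP} achieve $O(\log n)$.

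\runin{Hardness of embeddings.} Polynomial inapproximability is known for embedding general metrics into the line~\cite{BCIS} and into $\mathbb R^d$~\cite{MS}. Chepoi et al.~\cite{CDNRV} suggested that every constant factor might be NP-hard for embedding general metrics into trees. Theorem~\ref{thm:hard} confirms this.

\runin{Techniques.} Like~\cite{BCKNW}, we build the tree from fine to coarse along a compressed sequence of scales, use heavy paths~\cite{ST}, and fall back on the MST. Recovering a tree from a height function by bottleneck paths is standard~\cite{ABFPT,CDNRV}, and Kerr~\cite{Kerr} showed that coarsely tree-like geodesic spaces are within additive error of trees. Gluing spaces with bounded overlaps into a tree-like whole is the theme of Bestvina, Bromberg and Fujiwara~\cite{BBF}. Our reduction passes through a subsequence problem in the spirit of Maier~\cite{Maier}, and its parity argument is a relative of the circle obstruction in~\cite{BCKNW}.

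\section{Preliminaries}

Let $(S,d)$ be a metric space with $n\ge2$ points. Logarithms are binary, and running times count arithmetic operations and comparisons. In a spanning tree, the edge $pq$ has length $d(p,q)$. The MST has dilation at most $n-1$, since no edge on its path from $p$ to $q$ is longer than $d(p,q)$.

\runin{Metric trees.} A \emph{metric tree} is a finite tree with edge lengths, viewed as a union of line segments. It \emph{contains} $A\subseteq S$ if each element of $A$ has a position on it; positions may coincide. The \emph{hull} of a set is the union of the paths between its points. In a rooted tree, the \emph{depth} of a point is its distance from the root, $x\wedge y$ is the deepest common ancestor of $x$ and $y$, and the \emph{top} of a subtree is its point of least depth. If $\ell$ is the distance function and $o$ is the root, then
\begin{equation}\label{eq:lca}
\ell(x,y)=\ell(o,x)+\ell(o,y)-2\ell(o,x\wedge y).
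\end{equation}
The path from $p$ to $p'$ and the path from $q$ to $q'$ intersect in a path of length
\begin{equation}\label{eq:overlap}
\tfrac12\max\bigl\{0,\ \ell(p,p')+\ell(q,q')-\min\{\ell(p,q)+\ell(p',q'),\ \ell(p,q')+\ell(p',q)\}\bigr\}.
\end{equation}

\runin{Steiner points.} Gupta~\cite{Gupta} showed that a weighted tree $T$ with a set $S$ of terminals can be converted in linear time into a weighted tree $T'$ with vertex set $S$ such that $d_T\le d_{T'}\le 8d_T$ on $S$. We use this as follows.

\begin{lemma}\label{lem:steiner}
From a metric tree $T$ that contains $S$ and satisfies $d/a\le d_T\le a'd$ on $S$, we can compute a spanning tree of dilation at most $8aa'$ in linear time.
\end{lemma}
\begin{proof}
Each edge $pq$ of $T'$ has $d(p,q)\le a\,d_{T'}(p,q)$. Giving the edges of $T'$ their lengths under $d$ therefore yields distances at most $a\,d_{T'}\le 8aa'd$.
\end{proof}

\section{Technical overview}

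Let $T^*$ be an unknown spanning tree of dilation at most $c$. Three lengths interact at every scale:
\[
r,\qquad b=cr,\qquad R=c^2r.
\]
To see why, take two long parallel lines, each sampled with spacing $r$. Consecutive samples are within distance $b$ in $T^*$. Hence $T^*$ can route both lines along one common path only if they are within distance $O(b)$ of each other. We can recognise pairs of points that are this close, but all we may conclude is that their distance in $T^*$ is $O(R)$. So we should hope to learn $T^*$ up to an additive error $O(R)$, which is just enough to give dilation $O(c^2)$ to the pairs at distance $r$.

\begin{description}
\item[Clusters.] At each scale we maintain a partition of $S$ into clusters. Two clusters merge if they come within distance $r$, or if they run side by side for so long that their hulls in $T^*$ must intersect. As a result, every cluster is $b$-dense in its hull, and different hulls overlap only briefly.

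\item[Sketches.] For every cluster we compute a tree, its \emph{sketch}, that is within $O(R)$ of a copy of $T^*$ with shortened edges. Long distances in a sketch are therefore provably long in $T^*$, which justifies the second merging rule. The main difficulty is to combine the sketches of many small clusters without adding up their errors. We use a median of three independent estimates, and a longest-path computation that charges a penalty for every cluster it uses.

\item[Assembly.] A sketch may distort the distances inside its subclusters by $O(R)$, which is too much for them. We therefore splice in the trees already built for the subclusters. Pulling their overlaps apart costs $O(R)$ per heavy path, and this is the only source of the factor $\log n$.
\end{description}

The hard instances consist of zigzag curves that all join the same two points $s$ and $t$. A tree of small dilation has to fold each curve onto its path from $s$ to $t$. A uniformly sampled curve limits the turns that this path may take. If the samples of a curve become denser towards a vertical line, then the path must reproduce each crossing of that line. Together, these two kinds of constraints encode 3-colouring. Grading the density geometrically costs only a logarithmic factor in the number of points, and so the gap reaches almost $\sqrt n$.

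\runin{Organisation.} Section~\ref{sec:sketch} constructs sketches, and Section~\ref{sec:assemble} treats the assembly. Section~\ref{sec:alg} gives the algorithm and proves Theorem~\ref{thm:main}. Section~\ref{sec:hard}, which is independent of these three, proves Theorem~\ref{thm:hard}.

\section{Sketching the optimal tree}\label{sec:sketch}

Fix $c\ge\opt$ and a spanning tree $T^*$ of dilation at most $c$. We view $T^*$ as a metric tree with distance $d^*$, so that $d\le d^*\le cd$ on $S$. We write $[x,y]$ for a path and $\hull(X)$ for a hull in $T^*$. The algorithm knows $c$ but not $T^*$.

Fix also a scale $r>0$, and let $b=cr$ and $R=c^2r$. Note that $b\le R$. We write $\alpha\approx\alpha'$ if $|\alpha-\alpha'|=O(R)$, and to \emph{estimate} $\alpha$ means to compute such an $\alpha'$. All hidden constants in this section are absolute.

\subsection{Certified sets}

\begin{definition}[Certified set]\label{def:cert}
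A set $A\subseteq S$ is \emph{certified} at scale $r$ if it is a singleton, or if it is a disjoint union of certified sets $X$ and $Y$ and comes with one of the following \emph{witnesses}:
\begin{enumerate}[label=(\roman*),nosep]
\item a pair $(x,y)\in X\times Y$ with $d(x,y)\le r$;
\item three pairs $(x_i,y_i)\in X\times Y$ whose paths $[x_i,y_i]$ are pairwise disjoint.
\end{enumerate}
The sets in this recursive decomposition are the \emph{parts} of $A$. We store all parts and witnesses.
\end{definition}

A certified set remains certified at every larger scale.

\begin{lemma}[Density]\label{lem:dense}
If $A$ is certified, then every point of $\hull(A)$ is within $d^*$-distance $b$ of $A$.
\end{lemma}
\begin{proof}
We use induction on the decomposition. In case (i), $\hull(A)=\hull(X)\cup\hull(Y)\cup[x,y]$ and $d^*(x,y)\le b$. In case (ii), the hulls of $X$ and $Y$ intersect, as otherwise all three paths would contain the bridge between them. Hence $\hull(A)=\hull(X)\cup\hull(Y)$.
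\end{proof}

The next lemma locates the place where a point hangs off the hull of a subset. Its error does not grow with the depth of the decomposition, which is the reason for having three pairs in (ii).

\begin{lemma}[Extension]\label{lem:extend}
Let $B\subseteq A$ be certified sets. Let $F\colon T^*\to\mathbb R$ be $1$-Lipschitz and constant on each component of $T^*\setminus\hull(B)$. Given the values of $F$ on $B$ with error at most $\epsilon$, we can compute its values on $A$ with error at most $\epsilon+3R$ in $O(|A|^2)$ time.
\end{lemma}
\begin{proof}
Call $q\in A$ \emph{near} if $d(q,B)\le3b$. Give each near point the value of its closest point in $B$. Their $d^*$-distance is at most $3R$, so the error is as claimed.

Suppose that a part $X$ has no near point. Applying Lemma~\ref{lem:dense} to $X$ and to $B$ shows that their hulls are more than $b$ apart. So $\hull(X)$ lies in one component $K$ of $T^*\setminus\hull(B)$, and $F$ is constant on $K$.

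We now process, from the bottom up, the parts that contain a near point; $A$ is one of them. By symmetry, the only case to handle is a part $X\cup Y$ in which $Y$ has been processed and $X$ has no near point. If the witness is of type (i), then $[x,y]$ has length at most $b$ and stays in $K$. We give all of $X$ the value of $y$. If it is of type (ii), note that $K$ has a single boundary point, which lies on at most one of the three paths. Thus at least two of the $y_i$ lie in $K$. We give all of $X$ the median of the three values. In both cases the error remains at most $\epsilon+3R$.
\end{proof}

\subsection{Weightings and jumps}

A \emph{weighting} is a function $w\colon T^*\to[0,1]$ that is piecewise constant, with finitely many pieces. We write $w(I)$ for its integral over a path $I$, and $w[x,y]$ for $w([x,y])$. This is the distance in a copy of $T^*$ with shortened edges. In particular, $w[x,y]\le d^*(x,y)$, and \eqref{eq:lca} and \eqref{eq:overlap} apply. Weightings occur only in the analysis.

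\begin{lemma}\label{lem:reg}
Root $T^*$ at $o$, and let $w$ be a weighting. Consider finitely many points $z_v\in T^*$ and numbers $f(v)$ with minimum $0$, such that
\[
f(v)\le f(u)+w[z_u\wedge z_v,z_v]+\epsilon\qquad\text{for all }u,v.
\]
Then there is a weighting $w'\le w$ with $|w'[o,z_v]-f(v)|\le\epsilon$ for all $v$.
\end{lemma}
\begin{proof}
Let $F(x)=\min_u\bigl(f(u)+w[z_u\wedge x,x]\bigr)$. Then $F(o)=0$ and $f(v)-\epsilon\le F(z_v)\le f(v)$. As $x$ moves away from the root, each term of the minimum has slope $0$ or $w(x)$, and hence so does $F$. Let $w'$ be the slope of $F$.
\end{proof}

Let $A$ be certified. A \emph{jump} is a pair $p,q\in A$ with $d(p,q)\le3b$, and its \emph{cost} is $d(p,q)/3$. A \emph{chain} is a walk along jumps. Let $j_A(p,q)$ be the least cost of a chain from $p$ to $q$. Clearly $j_A\ge d/3$, and $j_A$ can only decrease when the set or the scale grows.

\begin{lemma}\label{lem:jump}
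The following hold for all $p,q\in A$, where distances are measured in $T^*$.
\begin{enumerate}[label=(\alph*),nosep]
\item Some chain from $p$ to $q$ has all its points within $b$ of $[p,q]$ and has cost at most $d^*(p,q)+b$.
\item For every $z\in[p,q]$, every chain from $p$ to $q$ has a point within $3R$ of $z$.
\item $j_A(p,q)\approx w_0[p,q]$, for a weighting $w_0$ that does not depend on $p$ and $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), cut $[p,q]$ into $\lceil d^*(p,q)/b\rceil$ pieces of length at most $b$. By Lemma~\ref{lem:dense}, we can replace each cut point by a point of $A$ within $b$ of it. Consecutive points then form jumps, each of cost at most $b$. For (b), the paths in $T^*$ of the jumps cover $[p,q]$, and each has length at most $3R$.

By (a) and (b), if $y\in A$ is within $b$ of $[p,q]$, then
\begin{equation}\label{eq:add}
j_A(p,q)\approx j_A(p,y)+j_A(y,q).
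\end{equation}
For (c), root $T^*$ at some $o\in A$. Given $p$ and $q$, choose $y\in A$ within $b$ of $z=p\wedge q$. By \eqref{eq:add} and (a),
\[
j_A(o,q)\le j_A(o,y)+j_A(y,q)\le j_A(o,p)+d^*(z,q)+O(R).
\]
Lemma~\ref{lem:reg} with $w\equiv1$ now gives a weighting $w_0$ with $w_0[o,\cdot]\approx j_A(o,\cdot)$ on $A$. Applying \eqref{eq:add} to $[o,p]$, $[o,q]$ and $[p,q]$ yields
$j_A(p,q)\approx j_A(o,p)+j_A(o,q)-2j_A(o,y)\approx w_0[p,q]$.
\end{proof}

\subsection{Combining sketches}

Jumps cut across the fine structure of a set. The distances found at smaller scales can therefore be much longer than $j_A$, and a sketch has to retain them.

\begin{lemma}[Sketch]\label{lem:sketch}
There is an absolute constant $\kappa\ge1$ for which the following holds. Let a certified set $A$ be partitioned into a family $\B$ of certified sets. Suppose that for each $B\in\B$ we are given a function $\ell_B$ on $B\times B$, and that there is a weighting $w_B$, vanishing outside $\hull(B)$, such that
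\begin{enumerate}[label=(H\arabic*),nosep,leftmargin=3em]
\item $|\ell_B(p,q)-w_B[p,q]|\le R$ and $\ell_B(p,q)\ge j_A(p,q)-R$ for all $p,q\in B$;
\item $w_B(I)\le R$ for every path $I$ in the hull of another member of $\B$.
\end{enumerate}
Then in $O(|A|^3)$ time we can compute a metric tree $L_A$ containing $A$, with distance $\ell_A$, such that for some weighting $w_A$ vanishing outside $\hull(A)$:
\begin{enumerate}[label=(S\arabic*),nosep,leftmargin=3em]
\item $|\ell_A(p,q)-w_A[p,q]|\le\kappa R$ and $\ell_A(p,q)\ge j_A(p,q)-\kappa R$ for all $p,q\in A$;
\item $|\ell_A(p,q)-\ell_B(p,q)|\le\kappa R$ for all $B\in\B$ and $p,q\in B$;
\item the hulls in $L_A$ of two different members of $\B$ share no path longer than $\kappa R$.
\end{enumerate}
\end{lemma}

We call $L_A$ the \emph{sketch} of $A$.

\begin{proof}
Root $T^*$ at an arbitrary $o\in A$, and let $w_0$ be as in Lemma~\ref{lem:jump}. A \emph{node} is a point of $A$ or a member of $\B$. Each node $v$ has a location $z_v\in T^*$. For a point $q$ we set $z_q=q$, and for $B\in\B$ we let $z_B$ be the top of $\hull(B)$.

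\runin{The excess of a subset.}
Fix $B\in\B$. By (H1) and density, every path $I\subseteq\hull(B)$ has $w_B(I)\ge w_0(I)-O(R)$. Let $f(x)$ be the integral of $w_B-w_0$ over $[o,x]\cap\hull(B)$. It follows that the running maximum $\max_{x'\in[o,x]}f(x')$ exceeds $f(x)$ by $O(R)$. This maximum grows only inside $\hull(B)$, and then at rate $w_B-w_0$. So it equals $\xi_B[o,x]$ for a weighting $\xi_B$ with
\[
\xi_B\le w_B\qquad\text{and}\qquad\xi_B\le1-w_0,
\]
and
\begin{equation}\label{eq:excess}
\xi_B[o,x]\approx w_B[o,x]-w_0[z_B,x]\qquad\text{for }x\in\hull(B).
\end{equation}

We can estimate $\xi_B[o,z_v]$ for every node $v$, as follows. Let $y\in B$. Lemma~\ref{lem:extend}, applied to $F=w_B[y,\cdot]$ with the values $\ell_B(y,\cdot)$, estimates $w_B[y,o]$. By density,
$w_0[z_B,y]\approx j_A(o,y)-\min_{y'\in B}j_A(o,y')$.
So \eqref{eq:excess} lets us estimate $\xi_B[o,\cdot]$ on $B$, and a second use of Lemma~\ref{lem:extend} estimates it on all of $A$. Finally, for $B'\in\B$, density gives $\xi_B[o,z_{B'}]\approx\min_{y\in B'}\xi_B[o,y]$. We obtain numbers $g_B(v)$ with
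\[
|g_B(v)-\xi_B[o,z_v]|\le\delta,
\]
where $\delta\ge R$ is a fixed absolute multiple of $R$.

\runin{Accumulating the excesses.}
Draw an arc $B\to v$ whenever $g_B(v)>\delta$. In that case $\xi_B[o,z_v]>0$, so $z_B$ is a proper ancestor of $z_v$. The arcs thus form an acyclic graph, and none of them enters $o$. We compute
\[
e(v)=\max\Bigl\{0,\ \max_{B\to v}\bigl(e(B)+g_B(v)-4\delta\bigr)\Bigr\}.
\]
The penalty $4\delta$ prevents errors from accumulating, in the following sense.

\begin{claim}\label{cl:e}
Let $u,v$ be nodes and $I=[z_u\wedge z_v,z_v]$. Let $w$ be a weighting with $\xi_B(J)\le w(J)+\delta$ for all $B\in\B$ and all paths $J\subseteq I$. Then $e(v)\le e(u)+w(I)+3\delta$.
\end{claim}
\begin{proof}[Proof of claim]
We use induction on $v$ along the arcs. We may assume that $e(v)=e(B)+g_B(v)-4\delta$ for an arc $B\to v$, as the case $e(v)=0$ is trivial. Split $I$ into $J'=I\cap[o,z_B]$ and $J=I\cap[z_B,z_v]$. Since $\xi_B[o,z_B]=0$ and $[z_B,z_v]\subseteq[o,z_u]\cup J$, we have $\xi_B[o,z_v]\le\xi_B[o,z_u]+\xi_B(J)$. Hence
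\[
e(v)\le e(B)+\xi_B[o,z_u]+w(J)-2\delta.
\]
If $B\to u$, then $e(u)\ge e(B)+\xi_B[o,z_u]-5\delta$, and the claim follows. Otherwise $\xi_B[o,z_u]\le2\delta$, and so $e(v)\le e(B)+w(J)$. The path $[z_u\wedge z_B,z_B]$ is either $J'$ or a single point. By induction, $e(B)\le e(u)+w(J')+3\delta$, which completes the proof.
\end{proof}

The claim applies to all pairs of nodes with $w=1-w_0$, and $e(o)=0$. By Lemma~\ref{lem:reg}, there is a weighting $w_e\le1-w_0$ with $w_e[o,z_v]\approx e(v)$. Let $w_A$ be $w_0+w_e$ on $\hull(A)$ and zero elsewhere. The computable \emph{height} $h(q)=j_A(o,q)+e(q)$ then satisfies
\begin{equation}\label{eq:height}
h(q)\approx w_A[o,q]\qquad\text{for }q\in A.
\end{equation}

\runin{Agreement on subsets.}
Let $q\in B\in\B$. We show that $e(q)\approx e(B)+\xi_B[o,q]$. For the upper bound, apply Claim~\ref{cl:e} with $u=B$, $v=q$ and $w=\xi_B$. This is allowed because $I\subseteq\hull(B)$, so that $\xi_{B'}(J)\le w_{B'}(J)\le R\le\delta$ for $B'\ne B$ by (H2). If $B\to q$, then the lower bound follows from the definition of $e$. Otherwise $\xi_B[o,q]\le2\delta$, and the claim with $u=q$ and $v=B$, for which $I$ is a single point, gives $e(q)\ge e(B)-3\delta$.

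Together with \eqref{eq:excess} and \eqref{eq:height}, this yields
\[
w_A[o,q]\approx w_0[o,q]+e(B)+\xi_B[o,q]\approx w_0[o,z_B]+e(B)+w_B[o,q].
\]
Thus $w_A[o,\cdot]-w_B[o,\cdot]$ is within $O(R)$ of a constant on $B$, and by density also on $\hull(B)$. By \eqref{eq:lca},
\begin{equation}\label{eq:agree}
w_A[x,y]\approx w_B[x,y]\qquad\text{for }x,y\in\hull(B).
\end{equation}

\runin{From heights to a tree.}
Let $m(p,q)$ be the maximum, over all chains from $p$ to $q$, of the least height on the chain. We have $0\le m(p,q)\le\min\{h(p),h(q)\}$ and $m(p,q)\ge\min\{m(p,y),m(y,q)\}$. So we obtain a rooted tree $L_A$ by taking a segment of length $h(p)$ ending at $p$, for each $p\in A$, and identifying the segments of $p$ and $q$ along their initial parts of length $m(p,q)$.

The function $w_A[o,\cdot]$ is $1$-Lipschitz and attains its minimum over $[p,q]$ at $p\wedge q$. By \eqref{eq:height} and Lemma~\ref{lem:jump}(a,b), it follows that $m(p,q)\approx w_A[o,p\wedge q]$. Hence
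\[
\ell_A(p,q)=h(p)+h(q)-2m(p,q)\approx w_A[p,q]\ge w_0[p,q]\approx j_A(p,q),
\]
which is (S1). Property (S2) follows from \eqref{eq:agree} and (H1). For (S3), consider a path shared by the hulls of $B$ and $B'$ in $L_A$. It lies on a path between two points $p,p'\in B$ and on a path between two points $q,q'\in B'$. By \eqref{eq:overlap}, its length is at most $w_A([p,p']\cap[q,q'])+O(R)$. This is $O(R)$ by \eqref{eq:agree} and (H2). We let $\kappa$ exceed the three hidden constants.

We invoked Lemma~\ref{lem:extend} $O(|A|)$ times, and the other steps take $O(|A|^3)$ time in total.
\end{proof}

\section{Assembling trees}\label{sec:assemble}

The next lemma replaces the hulls of the subsets in a sketch by given trees. It does not involve $T^*$.

\begin{lemma}[Assembly]\label{lem:assemble}
Let $L$ be a metric tree with distance $\ell$ that contains $A\subseteq S$. Let $\B$ be a partition of $A$ in which the hulls in $L$ of two different members share no path longer than $\eta$. For each $B\in\B$, let $T_B$ be a metric tree containing $B$ with $|d_{T_B}-\ell|\le\lambda$ on $B$. Then in $O(|A|^3)$ time we can compute a metric tree $T$ containing $A$ such that
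\begin{enumerate}[label=(T\arabic*),nosep,leftmargin=3em]
\item $d_T=d_{T_B}$ on each $B\in\B$;
\item $d_T(p,q)\ge\lambda$ if $p$ and $q$ lie in different members of $\B$;
\item $\ell-9\lambda\le d_T\le\ell+9\lambda+2\eta(1+\log n)$ on $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prune every tree to the hull of the set it contains and suppress unneeded vertices, so that it has linear size. Root $L$ anywhere, and let $L_B$ be the hull of $B$ in $L$.

\runin{Pulling the hulls apart.}
We first build a rooted tree $L'$ out of \emph{pieces}. A piece is a copy of a hull $L_B$ or of a downward path of $L$. Each piece is glued by its top to a copy of the same point in an earlier piece. Thus copies keep their depths, and an ancestor of a copy of $x$ is a copy of an ancestor of $x$. The first piece is the root, and we glue to it a copy of every hull that contains the root.

Decompose $L$ into heavy paths~\cite{ST}. Each runs from its top, which is the root or lies on its parent path, down to a leaf. The \emph{level} of a heavy path is one more than that of its parent, starting from $1$, and is at most $1+\log n$. We process these paths from the top down. When we reach a path $P$, every hull containing its top will have been copied.

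Call a hull \emph{long} if it shares more than $\eta$ of $P$. The long hulls meet $P$ in intervals that overlap pairwise by at most $\eta$, so none contains another. We can therefore write them, in terms of depth, as $[s_1,t_1],[s_2,t_2],\dots$, with $s_a<s_{a+1}$ and $t_a-\eta\le s_{a+1}$.

We trace a copy $P'$ of $P$ from top to bottom. From $s_a$ to $\min\{t_a,s_{a+1}\}$, or to $t_a$ for the last interval, it runs inside the copy of the $a$th long hull. Elsewhere it runs along new pieces. If $s_1$ is the top of $P$, then $P'$ starts in the existing copy of the first long hull. Otherwise it starts on the copy of the parent path, or at the root. Any $s_a$ that is not the top of $P$ is the top of its hull, and we glue a copy of that hull to the current end of $P'$. Afterwards, we glue to $P'$ a copy of every remaining hull whose top lies on $P$.

Let $x$ be a point other than the top on a heavy path $P$ of level $k$. We claim that any two copies of $x$ have a common ancestor at distance at most $k\eta$ from them. It suffices to compare the copy on $P'$ with the copy in some hull. Moving up by at most $\eta$ from the latter, we either meet $P'$ or reach a copy of the top of $P$. Indeed, if the hull is long, then $P'$ follows it except for at most the last $\eta$ of its interval. If it is not long, then within $\eta$ we reach the top of $P$ or the top of the hull, where it was glued to $P'$. The claim follows by induction on $k$, since the root has only one copy.

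Place each $p\in B$ in the copy of $L_B$. The ancestors of $p$ and $q$ in $L'$ at the depth of their deepest common ancestor in $L$ are copies of the same point. By the claim and \eqref{eq:lca},
\begin{equation}\label{eq:unzip}
\ell\le d_{L'}\le\ell+2\eta(1+\log n)\qquad\text{on }A.
\end{equation}

\runin{Replacing the hulls.}
The top $y$ of $L_B$ lies on a path between two points $p_1,p_2\in B$. Let $\rho$ be the point on the corresponding path in $T_B$ at distance $\min\{\ell(p_1,y),d_{T_B}(p_1,p_2)\}$ from $p_1$. Then $|d_{T_B}(\rho,p_i)-\ell(y,p_i)|\le\lambda$ for $i=1,2$. For $p\in B$ we have $\ell(y,p)=\max_i\bigl(\ell(p,p_i)-\ell(y,p_i)\bigr)$, and likewise for $\rho$ in $T_B$. Hence $|d_{T_B}(\rho,p)-\ell(y,p)|\le2\lambda$.

Attach a \emph{stem} of length $2\lambda$ above $\rho$, and give the top of the stem the depth of $y$. We replace the copy of $L_B$ by the resulting tree. This increases the depth of each $p\in B$ by between $0$ and $4\lambda$. For $p,p'\in B$, it changes the depth of $p\wedge p'$ by between $-\lambda/2$ and $9\lambda/2$.

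If another piece was glued to a point $x$ of the replaced piece, choose a descendant $p_x\in B$ of $x$. Glue that piece to the ancestor of $p_x$ in the new tree that has the same depth as $x$. All gluing points thus keep their depths. Let $T$ be the result of replacing all hulls in this way.

Property (T1) is clear. For (T2), the path between two of the trees $T_B$ contains the whole stem of the one that was glued later.

For (T3), let $p,q\in A$. Consider the last piece common to the sequences of pieces leading to $p$ and to $q$, and let $x$ and $x'$ be the points at which the two sequences leave it. If $p$ belongs to this piece, set $x=p_x=p$, and similarly for $q$. If the piece was not replaced, then the depth of $p\wedge q$ is unchanged. Otherwise, both before and after the replacement,
\[
\dep(p\wedge q)=\min\{\dep(x),\ \dep(x'),\ \dep(p_x\wedge p_{x'})\}.
\]
So this depth changes by between $-\lambda/2$ and $9\lambda/2$. By \eqref{eq:lca}, $|d_T-d_{L'}|\le9\lambda$ on $A$, and \eqref{eq:unzip} gives (T3).

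There are $O(|A|)$ heavy paths and hulls, and each is handled in $O(|A|^2)$ time.
\end{proof}

\section{The algorithm}\label{sec:alg}

\subsection{Description of the algorithm}

Algorithm~\ref{alg} takes a guess $c$ for $\opt$. With $\kappa$ from Lemma~\ref{lem:sketch}, let
\[
\Lambda=6\kappa+20\qquad\text{and}\qquad\beta=2\kappa(11+2\log n).
\]

\runin{Scales.} Set $r_0=0$. While some distance exceeds $r_i$, let $r_{i+1}$ be the maximum of $\Lambda r_i$ and the smallest such distance. There are $O(n^2)$ scales, and the first one with $r_i\ge d(p,q)$ satisfies $r_i\le\Lambda\,d(p,q)$. We write $b_i=cr_i$ and $R_i=c^2r_i$.

\runin{Merging.} At scale $r_i$ we compute a partition $\A_i$ of $S$ into \emph{clusters}. We start with the clusters of $\A_{i-1}$ as \emph{groups}, and merge two groups $X$ and $Y$ whenever one of two rules applies.
\begin{enumerate}[label=(\roman*),nosep]
\item Some $x\in X$ and $y\in Y$ have $d(x,y)\le r_i$.
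\item Scan the points $x\in X$ with $d(x,Y)\le2b_i$, keeping each one whose $\ell_X$-distance to all points kept so far exceeds $(\kappa+4)R_i$. The rule applies if three points are kept. Its witness pairs each of them with a closest point of $Y$.
\end{enumerate}
The sketch of a group is always computed afresh by Lemma~\ref{lem:sketch}, with $\B$ the family of clusters of $\A_{i-1}$ that it contains.

\begin{algorithm}[t]
\caption{A spanning tree of dilation $O(c^2\log n)$, provided that $c\ge\opt$.}\label{alg}
\begin{algorithmic}[1]
\Require A metric space $(S,d)$ and a number $c\ge1$
\Ensure A spanning tree on $S$
\State Let $\A_0$ consist of the singletons, each with a one-point sketch and a one-point tree
\For{each scale $r_i$ with $i\ge1$, in increasing order}
  \State Let the groups be the members of $\A_{i-1}$, and compute their sketches at scale $r_i$
  \While{rule (i) or (ii) applies to two groups $X$ and $Y$}
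    \State Replace them by $X\cup Y$, record the witness, and compute the sketch of $X\cup Y$
  \EndWhile
  \State Let $\A_i$ be the set of groups
  \For{$A\in\A_i$}
    \State Assemble $T_A$ from $L_A$ and the trees $T_B$ of the clusters $B\in\A_{i-1}$ inside $A$,
    \Statex \hspace{4em} using Lemma~\ref{lem:assemble} with $\eta=\kappa R_i$ and $\lambda=(\beta/\Lambda+\kappa)R_i$
  \EndFor
\EndFor
\State Apply Lemma~\ref{lem:steiner} to the last tree $T_S$ and \Return the result
\end{algorithmic}
\end{algorithm}

\subsection{Correctness}

Assume that $c\ge\opt$. We show that the following invariants hold for every $A\in\A_i$.
\begin{description}[nosep]
\item[Certification] $A$ is certified at scale $r_i$, and its sketch satisfies (S1) at that scale.
\item[Separation] $w_A(I)\le\Lambda R_i$ for every path $I$ in the hull of another cluster of $\A_i$.
\item[Accuracy] $|d_{T_A}-\ell_A|\le\beta R_i$ on $A$.
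\item[Contraction] $d_{T_A}\ge d/33$ on $A$.
\end{description}
For $i=0$ they are trivial, with $w_A=0$. In the next two lemmas, we assume them for $i-1$ and write $b=b_i$ and $R=R_i$.

\begin{lemma}\label{lem:inv1}
Certification and Separation hold for $\A_i$, and every sketch computed at scale $r_i$ satisfies (S1)--(S3).
\end{lemma}
\begin{proof}
We have $\Lambda R_{i-1}\le R$, and the jump distance only decreases with the set and the scale. So the invariants for $i-1$ imply (H1) and (H2) for every certified group. The initial groups are certified, and rule (i) provides a witness of type (i).

Suppose that rule (ii) yields the pairs $(x_k,y_k)$. By (S1), $d^*(x_k,x_l)\ge w_X[x_k,x_l]>4R$ for $k\ne l$. Each path $[x_k,y_k]$ has length at most $2cb=2R$. The three paths are therefore disjoint, and they form a witness of type (ii). Thus all groups are certified, and Lemma~\ref{lem:sketch} applies to them.

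Suppose that Separation fails for clusters $A$ and $A'$. Since $w_A$ vanishes outside $\hull(A)$, there is a path $I\subseteq\hull(A)\cap\hull(A')$ with $w_A(I)>(6\kappa+20)R$. Its endpoints and its $w_A$-midpoint are pairwise more than $(3\kappa+10)R$ apart under $w_A$. By density, each of them is within $b$ of a point $x_k\in A$ and of a point of $A'$. Hence $d(x_k,A')\le2b$, and (S1) gives $\ell_A(x_k,x_l)>2(\kappa+4)R$ for $k\ne l$.

The scan in rule (ii) leaves each $x_k$ within $\ell_A$-distance $(\kappa+4)R$ of a kept point, and no kept point can serve two of them. So three points are kept. This contradicts the termination of the merging loop.
\end{proof}

\begin{lemma}\label{lem:inv2}
Accuracy and Contraction hold for $\A_i$.
\end{lemma}
\begin{proof}
Let $B\in\A_{i-1}$ lie inside $A\in\A_i$. By Accuracy for $B$ and (S2), $|d_{T_B}-\ell_A|\le\beta R/\Lambda+\kappa R=\lambda$ on $B$. In view of (S3), Lemma~\ref{lem:assemble} applies. Since $\Lambda\ge18$, property (T3) gives
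\[
|d_{T_A}-\ell_A|\le9\lambda+2\kappa R(1+\log n)\le\beta R/2+\kappa(11+2\log n)R=\beta R.
\]
For two points in the same $B$, Contraction is inherited through (T1). For all other pairs, we use (S1), (T3), (T2) and $\kappa R\le\lambda$ to obtain
\[
d\le3j_A\le3(\ell_A+\kappa R)\le3(d_{T_A}+10\lambda)\le33\,d_{T_A}.\qedhere
\]
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $c\ge\opt$. Let $p\ne q$, and let $r_i$ be the first scale with $r_i\ge d(p,q)$. By rule (i), $p$ and $q$ lie in one cluster $A\in\A_i$. In particular, the last partition is $\{S\}$. By (T1), later scales do not change the tree distance of $p$ and $q$. Accuracy, (S1) and $r_i\le\Lambda\,d(p,q)$ give
\[
d_{T_S}(p,q)=d_{T_A}(p,q)\le d^*(p,q)+(\kappa+\beta)R_i=O(c^2\log n)\cdot d(p,q).
\]
By Contraction and Lemma~\ref{lem:steiner}, the output has dilation $O(c^2\log n)$.

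There are $O(n^2)$ scales and $n-1$ merges in total. Each scale and each merge costs $O(n^3)$ time for sketching, testing the rules and assembling. One run therefore takes $O(n^5)$ time.

We run the algorithm for $c=1,2,4,\dots,2^{\lceil\log n\rceil}$. A run with $c<\opt$ may reach an undefined step or exceed its time bound, in which case we discard it. We return the tree of least dilation among the outputs and the MST. One of the guesses lies in $[\opt,2\,\opt]$, so this tree has dilation $O(\min\{\opt^2\log n,n\})$. The approximation ratio is $O(\min\{\opt\log n,\ n/\opt\})$, and the minimum is at most the geometric mean $\sqrt{n\log n}$.
\end{proof}

\section{Hardness in the plane}\label{sec:hard}

Consider a path whose vertices $0,\dots,M$ are called \emph{stations}. The edge between stations $g-1$ and $g$ is \emph{gate} $g$. A \emph{route} is a walk from $0$ to $M$ that visits these two stations only at its ends. We identify a route with the word of gates that it crosses. A \emph{route system} is a family of routes in which every gate is \emph{owned} by at most one route, and gates $1$ and $M$ have no owner. Its \emph{size} is the total number of steps.

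\begin{definition}
A \emph{strong solution} of a route system is a route $W$ such that, for each route $U$ of the system, the directed steps of $W$ can be matched in order to equal steps of $U$, and every step of $U$ across a gate that it owns is matched. A \emph{weak solution} is a word $Z$ such that, for each route $U$:
\begin{enumerate}[label=(W\arabic*),nosep,leftmargin=3.2em]
\item some non-decreasing map from the positions of $Z$ to those of $U$ preserves letters;
\item the restriction of $U$ to the gates that it owns is a subsequence of $Z$.
\end{enumerate}
\end{definition}

\subsection{From routes to points}

\begin{lemma}\label{lem:geom}
Given a route system of size $H$ and a power of two $D\ge H$, we can construct a set of $n$ points in the plane, with $D^2\le n=O(HD^2\log D)$ and in time polynomial in $n$, such that
\begin{enumerate}[label=(\alph*),nosep]
\item if there is a strong solution, then $\opt=O(HD)$;
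\item if $\opt\le D^2/4$, then there is a weak solution.
\end{enumerate}
\end{lemma}

\begin{proof}
Place station $i$ at abscissa $2iD$, and represent gate $g$ by the vertical line at abscissa $(2g-1)D$. Number the steps of all routes from $1$ to $H$, one route after another. Draw step $k$ as a horizontal \emph{row} at ordinate $k$ between its two stations. Join consecutive rows of a route by a vertical unit \emph{connector} at their common station. Finally, add two vertical \emph{bars} at stations $0$ and $M$, from ordinate $0$ to $H$. Each route, extended along the bars, is now a curve from $s=(0,0)$ to $t=(2MD,0)$.

A row is \emph{owned} if its route owns its gate. We sample the bars, the connectors and the unowned rows with spacing $1/D$. We sample an owned row with spacing $1/D^2$ within distance $1$ of its gate, and with spacing $2^i/D^2$ at distances between $2^i$ and $2^{i+1}$, for $0\le i<\log D$. Let $S$ be the set of samples. The bounds on $n$ follow.

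A \emph{link} is a pair of consecutive samples on a segment. Every link has length at most $1/D$. A link on an owned row at distance $x$ from its gate has length at most $\max\{1,x\}/D^2$.

\runin{Proof of (a).}
Let $W$ be a strong solution. We build a metric tree $T$ out of straight segments, where segments that cross or overlap in the plane are not identified. Thus $d_T$ is at least the Euclidean distance.

The tree has a \emph{spine} with one horizontal segment for each step of $W$. If the gate of the step has an owner, this segment is the matched row of the owner. Otherwise it lies at ordinate $0$. Consecutive segments are joined vertically at their common station. All owned rows are now on the spine.

Attach each sample of any other matched row, by a vertical edge, to the spine segment of the corresponding step. In each route, the first and last steps are matched, so a maximal run of unmatched steps is a closed walk between two consecutive steps of $W$. For each such run, glue a new horizontal segment spanning all stations to the end of the preceding spine segment. Attach the samples of the run's rows to it by vertical edges. Attach the inner samples of each connector to the point where the end of the preceding row is attached or placed. Attach the remaining samples of the two bars to the two ends of the spine. All vertical edges have length at most $H$.

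A link on an owned row has dilation $1$. Every other link has length $1/D$, and its endpoints are at distance $O(H)$ in $T$. So all links have dilation $O(HD)$. The drawing consists of unit edges of the integer grid. Two samples at distance less than $1$ therefore lie on equal or adjacent grid edges, and they are joined by links of total length at most $\sqrt2$ times their distance. Such pairs also have dilation $O(HD)$. So do all other pairs, because $T$ has diameter $O(HD)$. Lemma~\ref{lem:steiner} now gives $\opt=O(HD)$.

\runin{Proof of (b).}
Let $T$ be a spanning tree of dilation at most $D^2/4$. The path in $T$ between the endpoints of a link has length at most $D/4$. For a link on an owned row at distance $x$ from its gate, it has length at most $\max\{1,x\}/4$. We draw two conclusions about a link whose path meets the line of gate $g$. First, the link lies on a row across $g$. Second, if this row is owned, then $x\le1/4$, and the path meets the line only within $1/4$ of the row's ordinate.

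An edge of $T$ \emph{crosses} $g$ if exactly one of its endpoints is strictly to the right of the line of $g$. Let $\pi$ be the path in $T$ from $s$ to $t$. Fix a route $U$, and concatenate the paths of the links along its curve into a walk $\omega$ in $T$ from $s$ to $t$. The edges of $\pi$ are exactly those that $\omega$ traverses an odd number of times, and their first traversals occur in their order along $\pi$. In particular, they have length at most $D/4$, so each crosses at most one gate. Let $Z$ list the gates crossed along $\pi$. This word does not depend on $U$.

An edge of $\pi$ that crosses $g$ is first traversed during a row of $U$ across $g$. Mapping the edge to this row proves (W1).

For (W2), consider an owned row of $U$ across $g$ at ordinate $k$. Its portion of $\omega$ starts and ends on opposite sides of $g$, and so crosses $g$ an odd number of times. All these crossings are within $1/4$ of ordinate $k$. The rest of $\omega$ does not cross $g$ there, since all rows of $U$ across $g$ are owned. Hence some edge crossing $g$ is traversed an odd number of times in this portion and never outside it. That edge lies on $\pi$. The edges found for different owned rows appear along $\pi$ in the order of the rows, which proves (W2).
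\end{proof}

\subsection{From colourings to routes}

\begin{lemma}\label{lem:colour}
Given a graph $G$ with $N$ vertices and edges in total, we can construct in polynomial time a route system of size $H$, with $N\le H=O(N^2)$. It has a strong solution if $G$ is $3$-colourable, and no weak solution otherwise.
\end{lemma}

\begin{proof}
Let $V=\{1,\dots,k\}$ be the vertex set. From left to right, name the gates
\[
\mathsf s,\ \gL,\ \ga_1,\gb_1,\ \dots,\ \ga_k,\gb_k,\ \gR,\ \mathsf t .
\]
The gates $\ga_v$ and $\gb_v$ form \emph{block} $v$. A \emph{sweep} is a walk that uses only block gates and leads from the left of block $1$ to the right of block $k$. Writing $\overline X$ for the reversal of $X$, an odd number of sweeps define the route
\[
\langle X_1,\dots,X_l\rangle=\mathsf s\,\gL\ X_1\ \gR\gR\ \overline{X_2}\ \gL\gL\ X_3\cdots X_l\ \gR\,\mathsf t .
\]

For $I\subseteq V$, the sweep $X_I$ passes the blocks in order. It passes block $v$ as $\ga_v\gb_v$ if $v\notin I$, and as the \emph{zigzag} $\ga_v\gb_v\gb_v\ga_v\ga_v\gb_v$ if $v\in I$. For an edge $uv$ with $u<v$, the sweep $Y_{uv}$ follows $X_{V\setminus\{u,v\}}$ to the right of block $v$, returns directly to the left of block $u$, and follows $X_{V\setminus\{u,v\}}$ again from there. The system has the following routes, each with $O(k)$ steps:
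\begin{itemize}[nosep]
\item the \emph{frame} $\langle X_V,X_V,X_V\rangle$, which owns $\gL$ and $\gR$;
\item for each vertex $v$, the route made of five copies of $X_{V\setminus\{v\}}$, which owns $\ga_v$ and $\gb_v$;
\item for each edge $uv$, the route $\langle Y_{uv},Y_{uv},Y_{uv}\rangle$, which owns nothing.
\end{itemize}

\runin{A colouring gives a strong solution.}
Let $I_1,I_2,I_3$ be the colour classes, and let $W=\langle X_{I_1},X_{I_2},X_{I_3}\rangle$. It suffices to obtain $W$ from each route by deleting closed subwalks that use none of its own gates. A zigzag can be straightened by such a deletion. This settles the frame.

Let vertex $v$ have colour $i$. Sweeps $i$, $i+1$ and $i+2$ of its route pass block $v$ in alternating directions. Delete the closed subwalk between the first two of these passes, and the one between the last two. The three sweeps merge into a single one with a zigzag in every block. Now straighten the zigzags that are not in $W$. None of them is in block $v$.

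The sweep $Y_{uv}$ passes blocks $u$ and $v$ three times each. Deleting the closed subwalk between the first two passes of block $u$ leaves $X_{V\setminus\{v\}}$. Deleting the one between the last two passes of block $v$ leaves $X_{V\setminus\{u\}}$. Every colour class misses $u$ or $v$, so $Y_{uv}$ reduces to each $X_{I_i}$.

\runin{A weak solution gives a colouring.}
Let $Z$ be a weak solution. By (W2) for the frame, we can write $Z=Z_0\,\gL\,Z_1\,\gR\,\overline{Z_2}\,\gL\,Z_3\,\gR\,Z_4$. For any route $\langle X_1,X_2,X_3\rangle$ of the system, the map in (W1) must send the four displayed letters into $\gL$, $\gR\gR$, $\gL\gL$ and $\gR$, in this order. So $Z_0$ and $Z_4$ contain no block gates, and the block gates of $Z_i$ map monotonically into $X_i$ for $i=1,2,3$.

Give $v$ a colour $i$ for which $\gb_v\ga_v$ is a subsequence of $Z_i$. Such an $i$ exists. Otherwise the restriction of $Z$ to block $v$ would have the form $\ga_v^*\gb_v^*\ga_v^*\gb_v^*$, with at most four runs of equal letters. But by (W2) it contains the restriction of the route of $v$, which has six runs.

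Suppose that adjacent vertices $u<v$ both have colour $i$. Since $Z_i$ maps monotonically into the sweep $X_V$ of the frame, its letters from block $u$ precede those from block $v$. Hence $\gb_u\ga_u\gb_v\ga_v$ is a subsequence of $Z_i$. These four letters are distinct, so they also form a subsequence of $Y_{uv}$. However, the restriction of $Y_{uv}$ to the two blocks is
\[
\ga_u\gb_u\ga_v\gb_v\ \ \gb_v\ga_v\gb_u\ga_u\ \ \ga_u\gb_u\ga_v\gb_v .
\]
The earliest occurrence of $\gb_u\ga_u$ ends at the eighth letter, and the only later $\gb_v$ is the last letter. This contradiction shows that the colouring is proper.
\end{proof}

\subsection{Choosing the parameters}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Lemmas~\ref{lem:geom} and~\ref{lem:colour} turn a graph into a point set with $\opt=O(HD)$ if the graph is $3$-colourable, and $\opt>D^2/4$ otherwise. The ratio between the two bounds is
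\begin{equation}\label{eq:gap}
\Omega(D/H)=\Omega\bigl(\sqrt n\,/\,(H^{3/2}\sqrt{\log n})\bigr).
\end{equation}

For (a), let $D$ be the least power of two that is at least $H^{3/\eps}$. Then $n$ is polynomial in $N$ and $H^{3/2}\le n^{\eps/4}$, so \eqref{eq:gap} exceeds $n^{1/2-\eps}$ for large $N$. Moreover, $(HD)^{2-\eps}\log^{O(1)}n\le(D^2/H)\log^{O(1)}H=o(D^2)$. Either kind of algorithm would therefore decide $3$-colourability in polynomial time.

For (b), recall that under ETH, $3$-colourability of graphs with $N$ vertices and edges cannot be decided in $2^{o(N)}$ time~\cite{IPZ}. Let $D=2^{\lceil N^{0.9}\rceil}$, which exceeds $H$ for large $N$. Then $\log n=\Theta(N^{0.9})$ and $H^{3/2}=O(N^3)=O(\log^{10/3}n)$. So \eqref{eq:gap} is $\Omega(\sqrt n/\log^{23/6}n)$, which exceeds $\sqrt n/\log^4n$ for large $N$. An algorithm with the latter ratio would decide $3$-colourability in time $n^{O(1)}=2^{o(N)}$.
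\end{proof}

\section{Conclusion}

Assuming $\mathrm P\ne\mathrm{NP}$, the best polynomial-time approximation ratio for the minimum dilation tree is $n^{1/2\pm o(1)}$, and the best exponent of $\opt$ in the dilation is $2$. The answer is the same for the plane and for arbitrary metrics, and hence for every $\mathbb R^d$ with $d\ge2$ and for doubling spaces. Our hard instances have polynomial spread, so bounding the spread by a polynomial does not help in general.

We have not determined the logarithmic factors. Under ETH, the best ratio lies between $\sqrt n/\log^4n$ and $O(\sqrt{n\log n})$. The logarithm in the upper bound enters only in Lemma~\ref{lem:assemble}, and we do not know whether dilation $O(\opt^2)$ can be achieved in polynomial time. We have also made no attempt to optimise the constants or the running time.

\end{document}
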